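\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{propo}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Uniform rectifiability and quasiconformal mappings with Carleson dilatation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the plane, the rectifiability of a quasicircle is governed by a Carleson condition on the square of the dilatation. We show that this condition gives rectifiability results in every dimension and codimension. If it holds with respect to a uniformly rectifiable set $E\subset\R^n$, the quasiconformal mapping is bilipschitz on very big pieces of $E$. If the Carleson norm is small, the image of $E$ is uniformly rectifiable. In particular, the logarithm in the theorem of Badger, Gill, Rohde and Toro on quasispheres can be removed. As an application we prove the Teichm\"uller--Wittich--Belinskii theorem in $\R^n$.
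\end{abstract}

\section*{Introduction}

A sense-preserving homeomorphism $f$ of $\R^n$, $n\ge2$, is $K$-quasiconformal if it belongs to $W^{1,n}_{\rm loc}$ and its dilatation $K_f=\|Df\|^n/J_f$ is at most $K$ almost everywhere. We measure the failure of conformality by the bounded function
$$
\mu=K_f-1 .
$$
The other usual dilatations give comparable functions, and for $n=2$ so does the modulus of the Beltrami coefficient.

A quasiconformal mapping may send a sphere onto a surface of larger Hausdorff dimension. One would like to know how small $\mu$ has to be near a rectifiable set for the image to remain rectifiable. In the plane this is well understood. Carleson \cite{C} and Anderson, Becker and Lesley \cite{ABL} found that a square Dini condition on $\mu$ suffices, and that the exponent $2$ cannot be increased. The scale invariant form of their condition is the following.

\begin{known}[see \cite{S,AZ,Mc,BJ}]\label{thA}
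Let $f$ be a quasiconformal mapping of the plane such that $\mu^2\,dx\,dy/|y|$ is a Carleson measure. Then $f(\R)$ is a Bishop--Jones curve, so that it shares a big piece with a chord-arc curve at every location and scale. If the Carleson norm is small enough, $f(\R)$ is a chord-arc curve.
\end{known}

The proofs use the linearity of the Beltrami equation or the theory of univalent functions, and neither is available for $n\ge3$. In space, Mattila and Vuorinen \cite{MV} and Reshetnyak \cite{R} obtained rectifiability from Dini conditions of the first order. Badger, Gill, Rohde and Toro came within a logarithm of the exponent~$2$. Let $k(t)$ be the essential supremum of $\mu$ in the shell $1-t<|y|<1+t$.

\begin{known}[see \cite{BGRT}]\label{thB}
If $f$ is a quasiconformal mapping of $\R^n$ and
$$
\int_0^1k(t)^2\log^2\Big(e+\frac1{k(t)}\Big)\frac{dt}t<\infty,
$$
then $f(S^{n-1})$ is rectifiable.
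\end{known}

Azzam, Badger and Toro \cite{ABT} went on to find bilipschitz pieces in quasiplanes of any codimension, again under hypotheses on the maximal distortion in whole balls. Azzam \cite{Az} characterized the existence of such pieces by the affine approximation of the mapping itself. Two questions remain after these works. Is the logarithm in Theorem~\ref{thB} needed? More importantly, does Theorem~\ref{thA} hold in space? Its hypothesis is an integral one, and does not force the supremum of $\mu$ to be small in any ball centered on the set.

We answer both questions, and we allow the line to be replaced by any uniformly rectifiable set $E\subset\R^n$ of dimension $d$, $1\le d\le n-1$. Put
$$
\sigma=\HH^d|_E,\qquad \delta(y)=\dist(y,E),\qquad d\nu=\frac{\mu(y)^2}{\delta(y)^{n-d}}\,dy,
$$
and let $L(z,r)=\diam f(B(z,r))/2r$. The Carleson condition reads
\begin{equation}\label{carl}
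\nu(B(z,r))\le\varepsilon^2r^d,\qquad z\in E,\ 0<r<r_0. \tag{C}
\end{equation}

\begin{theo}\label{th1}
Let $f$ be $K$-quasiconformal and $E$ uniformly rectifiable. Suppose that \eqref{carl} holds with $r_0=\infty$ and some $\varepsilon>0$, not necessarily small. Let $B=B(z_0,R)$ with $z_0\in E$ and $R\le\diam E$. For each $M\ge1$ there is a set $G\subset E\cap B$ with
$$
\sigma(B\setminus G)\le CM^{-c/(\varepsilon+\varepsilon^2)}R^d
$$
such that
$$
\frac1{CM}\le\frac{|f(y)-f(z)|}{L(z_0,R)\,|y-z|}\le CM,\qquad z\in G,\ y\in B\setminus\{z\}.
$$
The constants $c,C>0$ depend only on $n$, $K$ and the uniform rectifiability constants of $E$.
\end{theo}

\begin{theo}\label{th2}
Let $E$ be uniformly rectifiable, $K\ge1$ and $d\le p<\infty$. There is $\varepsilon>0$ with the following property. Suppose that a $K$-quasiconformal mapping $f$ satisfies \eqref{carl} for some $r_0>0$, with $r_0=\infty$ if $E$ is unbounded. Then $f(E)$ is uniformly rectifiable. Moreover, there is $g\in L^p_{\rm loc}(\sigma)$ such that $|f(y)-f(z)|\le g(z)|y-z|$ whenever $z\in E$ and $|y-z|\le1$.
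\end{theo}

A very special case is the square Dini theorem in space.

\begin{coro}\label{co1}
If $\int_0^1k(t)^2\,dt/t<\infty$, then $f(S^{n-1})$ is uniformly rectifiable, and $f|_{S^{n-1}}$ belongs to $W^{1,p}$ for every $p<\infty$.
\end{coro}

Our use of a weighted space is motivated by the work of Astala and Gonz\'alez \cite{AG}, who showed that the Carleson condition in the plane is best read in the weighted space $L^2(dx\,dy/|y|)$. Their estimate for the Beurling transform on that space has three parts. The local part is an unweighted $L^2$ identity. The distant part is dominated by a positive kernel, which is bounded on the weighted space by Schur's test. Finally, a square function estimate gives control on the line. Our proof has three similar parts, with the space $L^2(dy/\delta^{n-d})$. As there is no linear equation, we estimate the mapping directly. Let $e(z,r)$ be the normalized $L^1$ distance from $f$ to the similarities at the point $z$ and the scale $r$, defined in \eqref{defe}.

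\begin{theo}\label{th3}
Every $K$-quasiconformal mapping of $\R^n$ satisfies
\begin{equation}\label{main}
e(z,r)\le C(n,K)\int_{\R^n}\frac{r^{1/2}\mu(y)}{(r+|y-z|)^{n+1/2}}\,dy. \tag{P}
\end{equation}
Consequently, for every $d$-regular set $E$ with $0<d<n$,
$$
\int_E\int_0^\infty e(z,r)^2\,\frac{dr}r\,d\sigma(z)\le C\int_{\R^n}\frac{\mu(y)^2}{\delta(y)^{n-d}}\,dy .
$$
\end{theo}

The point of \eqref{main} is that it is linear in the \emph{averages} of $\mu$. Reshetnyak's stability theorem \cite{R} is linear in the supremum of $\mu$. It offers another route to statements such as Corollary~\ref{co1}, but does not apply under \eqref{carl}. Planar estimates of the type \eqref{main} are due to Dyn'kin \cite{Dy}, and a related $L^2$ rigidity theorem for conformal matrices is due to Faraco and Zhong \cite{FZ}. We linearize as Reshetnyak does, and we borrow the Caccioppoli argument of Evans \cite{Ev} for quasiconvex integrals.

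The same estimates describe the behaviour of $f$ at individual points.

\begin{theo}\label{th4}
Let $f$ be a quasiconformal mapping of $\R^n$.
\begin{enumerate}
\item[(a)] If $\int_{B(z,1)}\mu(y)|y-z|^{-n}dy<\infty$, then $f$ is differentiable at $z$, and $Df(z)$ is a positive multiple of a rotation.
\item[(b)] Let $E$ be a countably $d$-rectifiable set, $1\le d\le n-1$. At $\HH^d$-almost every $z\in E$ for which $\int_{B(z,1)}\mu(y)^2|y-z|^{-n}dy<\infty$, the quotient $|f(y)-f(z)|/|y-z|$ has a finite positive limit as $y\to z$.
\end{enumerate}
\end{theo}

For $n=2$, part (a) is the classical theorem of Teichm\"uller, Wittich and Belinskii. In space, the size of $|f(y)-f(z)|$ under this condition was studied by Bishop, Gutlyanskii, Martio and Vuorinen \cite{BGMV}. Differentiability was obtained in \cite{R} from a Dini condition on the supremum of $\mu$. We are not aware of an earlier proof of (a) for $n\ge3$.

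Section~\ref{s1} collects the results that we quote. Theorem~\ref{th3} is proved in Section~\ref{s2}. In Section~\ref{s3} we pass from a square function to the stretching of $f$ along Lipschitz images, and in Section~\ref{s4} we deduce Theorems~\ref{th1} and~\ref{th2}. Section~\ref{s5} contains the remaining proofs, a dimension estimate and an example.

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$, and $X\simeq Y$ if $X\lesssim Y\lesssim X$. Constants may always depend on $n$ and $K$, and on the constants of $E$ when a set $E$ is present. For a matrix, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm. We put $Q(z,r)=z+[-r,r]^n$ and $Q_r=Q(0,r)$, and $\langle g\rangle_Q$ is the mean of $g$ over $Q$.

\section{Definitions and known facts}\label{s1}

We use three standard properties of $K$-quasiconformal mappings of $\R^n$; see \cite{V,H,Ge}.

First, $f$ is quasisymmetric and locally H\"older continuous, with an exponent $\gamma=\gamma(n,K)>0$. Thus $L(z',r')\simeq L(z,r)$ if $r'\simeq r$ and $|z'-z|\lesssim r$, and
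\begin{equation}\label{qs}
|f(y)-f(z)|\simeq|y-z|\,L(z,|y-z|),\qquad \langle J_f\rangle_{B(z,r)}\simeq L(z,r)^n .
\end{equation}
Second, there is $\kappa=\kappa(n,K)>0$ such that Gehring's inequality
\begin{equation}\label{gehring}
\langle|Df|^{n+\kappa}\rangle_Q\lesssim\langle|Df|^n\rangle_Q^{1+\kappa/n}
\end{equation}
holds for all cubes $Q$. Third, the $K$-quasiconformal mappings with $f(0)=0$ and $L(0,1)=1$ form a compact family under locally uniform convergence, and a $1$-quasiconformal mapping of $\R^n$ is a similarity.

Let $\mathcal T$ be the set of maps $y\mapsto tOy+y_0$ with $t\ge0$ and $O\in SO(n)$. We define
\begin{equation}\label{defe}
e(z,r)=\min_{T\in\mathcal T}\frac{\langle|f-T|\rangle_{Q(z,r)}}{r\,L(z,r)},\qquad m(z,r)=\langle\mu\rangle_{Q(z,r)} .
\end{equation}
Comparing with a constant map, we see that $e\lesssim1$ and that a minimizer satisfies $|DT|\lesssim L(z,r)$. By \eqref{qs}, the mean distance from $f$ to any constant on $Q(z,r)$ is $\gtrsim rL(z,r)$. Hence there is $e_0=e_0(n,K)>0$ such that
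\begin{equation}\label{nondeg}
|DT|\simeq L(z,r)\qquad\text{if }e(z,r)\le e_0 .
\end{equation}

It is convenient to use a smooth version of the kernel in \eqref{main}:
$$
\mathcal K_r(y)=\frac{r^{1/2}}{(r^2+|y|^2)^{(2n+1)/4}},\qquad \beta(z,r)=(\mathcal K_r*\mu)(z).
$$
The symbol $\partial^j$ will stand for any derivative of order $j$ in the space variable and in $r$. We have $\beta\lesssim1$ and $r^j|\partial^j\beta|\lesssim\beta$. Also
\begin{equation}\label{slow}
\beta(z',r')\simeq\beta(z,r)\qquad\text{if }r'\simeq r,\ |z'-z|\lesssim r .
\end{equation}

A closed set $E$ is \emph{$d$-regular} if $\sigma(B(z,r))\simeq r^d$ for $z\in E$ and $0<r\le\diam E$. It is \emph{uniformly rectifiable} if, in addition, each of these balls contains a subset of $E$ of measure $\gtrsim r^d$ that lies in the image of a ball of radius $r$ in $\R^d$ under a map with Lipschitz constant $\lesssim1$. David and Semmes \cite{DS} proved that such sets have very big pieces of bilipschitz images:
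\begin{enumerate}
\item[(DS)] For each $\tau>0$ there is $M$ such that, for $z\in E$ and $r\le\diam E$, there are a measurable set $F\subset\R^d$ and an $M$-bilipschitz map $\Phi\colon F\to E\cap B(z,r)$ with $\sigma(B(z,r)\setminus\Phi(F))\le\tau r^d$.
\end{enumerate}
The case of bounded sets reduces to that of unbounded ones by adjoining a $d$-plane. By Kirszbraun's theorem, $\Phi$ extends to an $M$-Lipschitz map of $\R^d$.

For an $M$-Lipschitz map $\Phi\colon\R^d\to\R^n$ let
$$
\omega(x,r)=\min_{P\text{ affine}}r^{-1}\langle|\Phi-P|\rangle_{B(x,r)} .
$$
Then $\omega\le M$, and Dorronsoro's theorem \cite{Do} gives
\begin{equation}\label{dor}
\int_{B(x_0,R)}\int_0^R\omega(x,r)^2\,\frac{dr}r\,dx\lesssim M^2R^d .
\end{equation}

\section{The weighted estimate}\label{s2}

We start with the counterpart of the Schur lemma in \cite{AG}. It reduces Theorem~\ref{th3} to the inequality \eqref{main}.

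\begin{lem}\label{l1}
If $E$ is $d$-regular, $0<d<n$, then for every $g\ge0$
$$
\int_E\int_0^\infty(\mathcal K_r*g)(z)^2\,\frac{dr}r\,d\sigma(z)\lesssim\int_{\R^n}\frac{g(y)^2}{\delta(y)^{n-d}}\,dy .
$$
\end{lem}

\begin{proof}
The integral of $\mathcal K_r$ is a constant, so $(\mathcal K_r*g)^2\lesssim\mathcal K_r*g^2$. Now apply Fubini's theorem and
$$
\int_E\int_0^\infty\mathcal K_r(z-y)\,\frac{dr}r\,d\sigma(z)\simeq\int_E\frac{d\sigma(z)}{|z-y|^n}\lesssim\delta(y)^{d-n}.
$$
\end{proof}

The next lemma is the local $L^2$ estimate. Like the isometry of the Beurling transform, it rests on the fact that the Jacobian is a null Lagrangian. No smallness of $\mu$ is assumed.

\begin{lem}\label{l2}
Let $u(y)=f(y)-y$, and suppose that $|u|\le C_1$ on $Q_1$. Then, with a constant that also depends on $C_1$,
$$
\int_{Q_{1/2}}|Du|^2\lesssim\|u\|_{L^1(Q_1)}^2+\int_{Q_1}\mu^2 .
$$
\end{lem}

\begin{proof}
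For $n\times n$ matrices put
\begin{align*}
V(X)&=|X|^2+|X|^n, & G(X)&=|I+X|^n-n^{n/2}(1+\tr X),\\
W(X)&=|X|^n-n^{n/2}\det X, & N(X)&=\det(I+X)-1-\tr X .
\end{align*}
Then $G(X)=W(I+X)+n^{n/2}N(X)$. The function $G$ is the remainder in the first order Taylor expansion of $|\cdot|^n$ at $I$, so $G\simeq V$. The function $N$ is a sum of minors of order at least two. Hence $|N|\lesssim V$, and $\int N(Dv)=0$ for every compactly supported $v\in W^{1,n}$.

As a function of the singular values, $W(Df)$ is smooth, nonnegative and homogeneous of degree $n$, and it vanishes when they are all equal. Their ratios are at most $1+\mu$. Therefore
$$
W(Df)\lesssim\mu^2|Df|^n .
$$

Let $\Psi(s)=\int_{Q_s}V(Du)$ and $\frac12\le s<t\le1$. Take $v=\eta u$, where $\eta$ is supported in $Q_t$, equals $1$ on $Q_s$, and satisfies $0\le\eta\le1$ and $|\nabla\eta|\lesssim(t-s)^{-1}$. Since $\int_{Q_s}N(Du)=-\int_{Q_t\setminus Q_s}N(Dv)$ and $u$ is bounded, we get
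\begin{equation}\label{hole}
\Psi(s)\lesssim\int_{Q_s}\mu^2|Df|^n+\big(\Psi(t)-\Psi(s)\big)+\frac1{(t-s)^n}\int_{Q_t}|u|^2 .
\end{equation}

Consider the first term. As $f(Q_1)$ has bounded volume, there is a constant $M_0\ge1+\sqrt n$ with $\langle|Df|^n\rangle_{Q_s}\le M_0^n$. Let $P_i$ be the maximal dyadic subcubes of $Q_s$ on which the mean of $|Df|^n$ exceeds $M_0^n$. These means are at most $2^nM_0^n$, and $|Df|\le M_0$ almost everywhere outside the $P_i$. Minkowski's inequality gives $\langle|Du|^n\rangle_{P_i}\ge1$, so $\sum|P_i|\le\Psi(s)$. By \eqref{gehring}, for $M>M_0$,
$$
\int_{Q_s\cap\{|Df|>M\}}|Df|^n\le M^{-\kappa}\sum_i\int_{P_i}|Df|^{n+\kappa}\lesssim M^{-\kappa}\Psi(s).
$$
The first term in \eqref{hole} is thus at most $M^n\int_{Q_1}\mu^2+CM^{-\kappa}\Psi(s)$. We fix $M$ so large that the multiple of $\Psi(s)$ can be absorbed on the left.

For the last term, Poincar\'e's inequality on subcubes of side comparable to $\rho\in(0,1)$ gives
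$$
\int_{Q_t}|u|^2\lesssim\rho^2\Psi(t)+\rho^{-n}\|u\|^2_{L^1(Q_1)} .
$$
Take $\rho^2=c(t-s)^n$ with $c$ small. We arrive at
$$
(C+1)\Psi(s)\le\big(C+\tfrac12\big)\Psi(t)+\frac{C'\|u\|^2_{L^1(Q_1)}}{(t-s)^{n+n^2/2}}+C'\int_{Q_1}\mu^2 .
$$
Iterating along $s_j=1-\frac12\vartheta^j$, with $\vartheta<1$ close enough to $1$, proves the lemma.
\end{proof}

We also need a qualitative statement.

\begin{lem}\label{l3}
For every $e_1>0$ there is $\Lambda=\Lambda(e_1,n,K)\ge1$ such that $m(z,\Lambda r)\le\Lambda^{-n-1}$ implies $e(z,r)\le e_1$.
\end{lem}

\begin{proof}
Otherwise there are $K$-quasiconformal mappings $f_j$, normalized by $f_j(0)=0$ and $L(0,1)=1$, with $e(0,1)>e_1$ and $\int_{Q_j}\mu_j\le2^n/j$. We may assume that they converge to a quasiconformal mapping $f$, locally uniformly and weakly in $W^{1,n}_{\rm loc}$. The functions $\mu_j$ are uniformly bounded, so \eqref{gehring} and H\"older's inequality give $\int_Q\mu_jJ_{f_j}\to0$ for each closed cube $Q$. Hence
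$$
\int_Q\|Df\|^n\le\liminf_j\int_Q(1+\mu_j)J_{f_j}=\liminf_j|f_j(Q)|\le|f(Q)|=\int_QJ_f .
$$
So $f$ is $1$-quasiconformal, and therefore a similarity. This contradicts $e(0,1)>e_1$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
We shall find $\theta\in(0,\frac14)$ and $\Lambda\ge1$, depending only on $n$ and $K$, such that
\begin{equation}\label{decay}
e(z,\theta r)\le\theta^{1/2}e(z,r)+C\,m(z,\Lambda r).
\end{equation}
Since $e$ is bounded, iteration towards the large scales then gives
$$
e(z,r)\lesssim\sum_{j\ge0}\theta^{j/2}m(z,\Lambda\theta^{-j-1}r)\lesssim\beta(z,r).
$$
This is \eqref{main}, and the second assertion follows from Lemma~\ref{l1}.

The number $\theta$ will be chosen first, then $e_1\le e_0$, and $\Lambda$ is given by Lemma~\ref{l3}. If $m(z,\Lambda r)>\Lambda^{-n-1}$, then \eqref{decay} holds with a large $C$. So assume that $e:=e(z,r)\le e_1$, and write $m=m(z,r)$. By \eqref{nondeg} we may normalize so that $Q(z,r)=Q_1$ and the minimizer in \eqref{defe} is the identity. Then $L(0,1)\simeq1$, and $u=f-{\rm id}$ satisfies $\|u\|_{L^1(Q_1)}\lesssim e$ and $|u|\lesssim1$ on $Q_1$. Until the last step, the implicit constants do not depend on $\theta$.

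Consider the Ahlfors operator
$$
\cS u=\tfrac12(Du+Du^{T})-\tfrac1n(\dv u)I .
$$
The trace-free part of $Df^TDf=I+Du+Du^T+Du^TDu$ is $O(\mu|Df|^2)$. As $\mu$ is bounded, it follows that $|\cS u|\lesssim\mu+|Du|^2$. By Lemma~\ref{l2},
\begin{equation}\label{Su}
\int_{Q_{1/2}}|\cS u|\lesssim m+e^2 .
\end{equation}

The system $\dv\cS=\frac12\Delta+(\frac12-\frac1n)\nabla\dv$ is elliptic with constant coefficients, and its fundamental matrix $\Gamma$ satisfies $|\nabla\Gamma(y)|\lesssim|y|^{1-n}$. Put $u_1=\Gamma*\dv(\chi_{Q_{1/2}}\cS u)$. Then $\|u_1\|_{L^1(Q_1)}\lesssim m+e^2$. The function $u_2=u-u_1$ solves the homogeneous system inside $Q_{1/2}$, so its first and second derivatives are $O(e+m)$ on $Q_{1/4}$. Let $P$ be its Taylor polynomial of degree one at the origin. Then
\begin{equation}\label{taylor}
\theta^{-n-1}\|u-P\|_{L^1(Q_\theta)}\lesssim\Theta:=\theta e+\theta^{-n-1}(m+e^2).
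\end{equation}

Integrate the constant matrix $\cS P=\cS u-\cS(u-P)$ against a bump function of integral one adapted to $Q_\theta$. By \eqref{Su}, \eqref{taylor} and an integration by parts, $|\cS P|\lesssim\Theta$. The matrix $X=DP-\cS P$ is the sum of a scalar matrix and a skew-symmetric one. Thus $T(y)=P(0)+\exp(X)y$ belongs to $\mathcal T$. Moreover
$$
|\exp(X)-I-X|\lesssim(e+m)^2\lesssim e^2+m .
$$
We conclude that $\theta^{-n-1}\|f-T\|_{L^1(Q_\theta)}\lesssim\Theta$.

If $e_1$ is small in terms of $\theta$, the bound $\|u\|_{L^1(Q_1)}\lesssim e_1$ gives $L(0,\theta)\gtrsim1$. Hence
$$
e(0,\theta)\le C_0\theta e+C_0\theta^{-n-1}(m+e^2),\qquad C_0=C_0(n,K).
$$
Choose $\theta$ with $C_0\theta\le\frac12\theta^{1/2}$, and then $e_1$ so small that also $C_0\theta^{-n-1}e_1\le\frac12\theta^{1/2}$. Since $m\le\Lambda^nm(0,\Lambda)$, we obtain \eqref{decay}.
\end{proof}

\section{The square function controls the stretching}\label{s3}

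By Theorem~\ref{th3}, the logarithm of the stretching of $f$ changes by $O(\beta)$ from one scale to the next. We now show that, along a Lipschitz image of $\R^d$, these changes cancel up to errors of the second order.

We first need a smooth version of $L$. Fix a smooth radial function $\varphi\ge0$ on $\R^n$ of integral one, supported in the unit ball and positive for $|y|\le\frac12$. Let $\varphi_r(y)=r^{-n}\varphi(y/r)$ and $f_r=\varphi_r*f$. Define the following functions of $(z,r)$:
$$
A=Df_r,\qquad h=\partial_rf_r,\qquad q=(\varphi_r*J_f)^{2/n}\beta^2,\qquad \lambda=\big(\tfrac1n|A|^2+q\big)^{1/2}.
$$
Let $T$ be a minimizer in \eqref{defe}. Convolution with $\varphi_r$ reproduces $T$, and $\partial^j(f_r-T)=O(r^{1-j}L\beta)$ at the point $(z,r)$ by Theorem~\ref{th3}. Together with \eqref{qs}, this gives $|A|\lesssim L$, $q\simeq L^2\beta^2$ and, for each fixed $j\ge0$,
\begin{equation}\label{der}
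r^j|\partial^jh|+r^{j+1}|\partial^{j+1}A|\lesssim L\beta,\qquad r^j|\partial^jq|\lesssim L^2\beta^2,
\end{equation}
\begin{equation}\label{conf}
A^TA=\tfrac1n|A|^2I+O(L^2\beta).
\end{equation}
If $\beta$ is below a small constant, all singular values of $A$ are comparable to $L$, by \eqref{nondeg}. Otherwise $q\simeq L^2$. Hence
\begin{equation}\label{comp}
\tr(A\Pi A^T)+q\simeq L^2
\end{equation}
for every positive semidefinite matrix $\Pi$ of trace one. In particular $\lambda\simeq L$, and $b=\log\lambda$ satisfies
\begin{equation}\label{lip}
r|\partial b|\lesssim\beta .
\end{equation}

The following Littlewood--Paley lemma takes the place of Green's formula in \cite{AG}.

\begin{lem}\label{l4}
Let $a\colon\R^d\times(0,1]\to\R^d$ be smooth and supported over a bounded subset of $\R^d$. Write $a_r=a(\cdot,r)$, and suppose that
$$
\mathcal N^2=\int_0^1\big(\|a_r\|_2^2+r^4\|\nabla^2a_r\|_2^2\big)\frac{dr}r<\infty .
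$$
Put $X_t=\int_t^1\dv a_r\,dr$. Then $X_{2^{-j}}$ converges almost everywhere as $j\to\infty$, and $\|\sup_j|X_{2^{-j}}|\,\|_2\lesssim\mathcal N$.
\end{lem}

\begin{proof}
Let $H(\xi)^2=\int_0^1(1+r^2|\xi|^2)^2|\widehat{a_r}(\xi)|^2\,dr/r$, so that $\|H\|_2\lesssim\mathcal N$. By the Cauchy--Schwarz inequality,
$$
\int_0^t|\xi||\widehat{a_r}|\,dr\lesssim\min(1,t|\xi|)H,\qquad
\int_t^1|\xi||\widehat{a_r}|\,dr\lesssim\min\Big(1,\frac1{t|\xi|}\Big)H .
$$
Thus $X_t$ converges in $L^2$ to a function $X_0$ with $\|X_0\|_2\lesssim\mathcal N$. If $P_t$ denotes the Fourier multiplier $\exp(-t^2|\xi|^2)$, the same bounds give
$$
|\widehat{X_t}-\widehat{P_tX_0}|\lesssim\min\Big(t|\xi|,\frac1{t|\xi|}\Big)H .
$$
Therefore $\sum_j\|X_{2^{-j}}-P_{2^{-j}}X_0\|_2^2\lesssim\mathcal N^2$. The lemma now follows from the maximal theorem and Lebesgue's theorem, applied to $P_tX_0$.
\end{proof}

\begin{propo}\label{p1}
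Let $\Phi\colon\R^d\to\R^n$ be $M$-Lipschitz, and let $F$ be a measurable subset of a ball of radius $M$ on which $\Phi$ is $M$-bilipschitz. Suppose that
$$
s^2=\int_F\int_0^1\beta(\Phi(x),r)^2\,\frac{dr}r\,dx<\infty .
$$
Then $b(\Phi(x),r)$ has a finite limit as $r\to0$ for almost every $x\in F$. Moreover, for each $\tau>0$ there is $C=C(\tau,M,n,K)$ such that
$$
\sup_{0<r\le1}|b(\Phi(x),r)-b(\Phi(x),1)|\le C(s+s^2)
$$
for all $x\in F$ outside a set of measure $\tau$.
\end{propo}

\begin{proof}
Let $\psi$ be a function on $\R^d$ with the same properties as $\varphi$. Put
$$
\Phi_r=\psi_r*\Phi,\qquad v=D\Phi_r,\qquad \rho(x,r)=(\psi_r*\chi_F)(x).
$$
Thus $v$ is an $n\times d$ matrix. As in \eqref{der},
\begin{equation}\label{derphi}
r^j|\partial^j\partial_r\Phi_r|+r^{j+1}|\partial^{j+1}v|\lesssim\omega .
\end{equation}

\emph{The region of positive density.} Fix $\eta\in(0,\frac14)$ and let
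\begin{align*}
\mathcal R&=\{(x,r):0<r\le1,\ \rho(x,r)\ge\eta\},\\
F_\eta&=\{x\in F:\rho(x,r)>2\eta\text{ for all }0<r\le1\}.
\end{align*}
For each $x\in F\setminus F_\eta$ there is $r\le1$ with $|F\cap B(x,r/2)|\lesssim\eta r^d$. The Vitali lemma, applied to the balls $B(x,r/10)$, gives
\begin{equation}\label{vit}
|F\setminus F_\eta|\le C(M,d)\,\eta .
\end{equation}
From now on the constants may depend on $M$ and $\eta$.

If $(x,r)\in\mathcal R$, then $|F\cap B(x,r)|\gtrsim r^d$. As $\Phi$ is bilipschitz on $F$, its mean distance to any constant on $B(x,r)$ is $\gtrsim r$. On the other hand, the best affine approximation of $\Phi$ has gradient $v+O(\omega)$, so for a suitable constant this distance is $\lesssim r(|v|+\omega)$. Hence there is $c_1>0$ such that $|v|+\omega\ge2c_1$ on $\mathcal R$.

Let $\alpha$ be a smooth function of $v$ with values in $[0,1]$, equal to $0$ for $|v|\le c_1/2$ and to $1$ for $|v|\ge c_1$. Then
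\begin{equation}\label{alpha}
1-\alpha\lesssim\omega\qquad\text{on }\mathcal R .
\end{equation}

\emph{The tangential stretching.} Define
$$
Y=\frac{\alpha v}{|v|^2},\qquad \Pi=vY^T+\frac{1-\alpha}n\,I .
$$
These are smooth functions of $v$, and $\Pi$ is positive semidefinite of trace one. By \eqref{derphi}, their derivatives of order $j\ge1$ are $O(r^{-j}\omega)$.

We use a tilde for evaluation at $(\Phi_r(x),r)$, and in the rest of the proof $L$ and $\beta$ are evaluated at $(\Phi(x),r)$. Since $|\Phi_r-\Phi|\le Mr$, the chain rule shows that $\tilde A$, $\tilde h$, $\tilde q$ satisfy \eqref{der} as functions of $(x,r)$. Put
$$
w^2=\tr(\tilde A\Pi\tilde A^T)+\tilde q .
$$
By \eqref{conf}, \eqref{comp} and \eqref{lip},
\begin{equation}\label{wb}
w\simeq L,\qquad \log w(x,r)=b(\Phi(x),r)+O(\beta).
\end{equation}

We differentiate in $r$:
$$
\partial_rw^2=2\tr(\partial_r\tilde A\,\Pi\tilde A^T)+\tr(\tilde A^T\tilde A\,\partial_r\Pi)+\partial_r\tilde q .
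$$
The last term is $O(L^2\beta^2/r)$. The middle one is $O(L^2\beta\omega/r)$, by \eqref{conf} and because $\tr\partial_r\Pi=0$. In the first term we use $\partial_rA=Dh$ and \eqref{derphi}, which give
$$
\partial_r\tilde A=\widetilde{Dh}+O(L\beta\omega/r),\qquad \widetilde{Dh}\,v=D_x\tilde h .
$$
By \eqref{alpha}, the part $(1-\alpha)I/n$ of $\Pi$ contributes $O(L^2\beta\omega/r)$ on $\mathcal R$. Let $Z_1,\dots,Z_d$ be the columns of $\tilde AY/w^2$. We have shown that, on $\mathcal R$,
$$
\partial_r\log w=\sum_{i=1}^d\partial_{x_i}\tilde h\cdot Z_i+O\Big(\frac{\beta(\beta+\omega)}r\Big).
$$
Now $|Z_i|\lesssim1/L$, and $r^j|\nabla^jZ_i|\lesssim(\beta+\omega)/L$ for $j=1,2$. So the vector field $a$ with components $a_i=\tilde h\cdot Z_i$ satisfies, on $\mathcal R$,
\begin{equation}\label{div}
\partial_r\log w=\dv a+O\Big(\frac{\beta(\beta+\omega)}r\Big),\qquad r^j|\nabla^ja|\lesssim\beta\quad(j=0,1,2).
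\end{equation}

\emph{Integration.} Let $\zeta$ be a smooth function of $\rho$, equal to $0$ for $\rho\le\eta$ and to $1$ for $\rho\ge2\eta$. Then $r^j|\nabla^j\zeta|\lesssim1$. We apply Lemma~\ref{l4} to $\zeta a$. By \eqref{div}, \eqref{slow} and Fubini's theorem,
$$
\mathcal N^2\lesssim\int_0^1\int_{\R^d}\rho\,\beta^2\,dx\,\frac{dr}r\lesssim s^2 .
$$
If $x\in F_\eta$, then $\dv(\zeta a)=\dv a$ at $(x,r)$ for every $r\le1$. Thus
\begin{equation}\label{int}
\log w(x,1)-\log w(x,t)=X_t(x)+\int_t^1O\big(\beta(\beta+\omega)\big)\frac{dr}r .
\end{equation}
By \eqref{dor} and the Cauchy--Schwarz inequality, the function $U(x)=\int_0^1\beta(\beta+\omega)\,dr/r$ satisfies $\int_FU\lesssim s^2+s$.

Let $\Sigma(x)^2=\int_0^1\beta^2\,dr/r$. By \eqref{slow} we have $\sup_{r\le1}\beta\lesssim\Sigma(x)$, and $\beta\to0$ as $r\to0$ wherever $\Sigma(x)<\infty$. We use \eqref{int} for $t=2^{-j}$, \eqref{wb} to return to $b$, and \eqref{lip} between consecutive dyadic scales. It follows that $b(\Phi(x),r)$ converges almost everywhere on $F_\eta$, and that on this set
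$$
\sup_{r\le1}|b(\Phi(x),r)-b(\Phi(x),1)|\lesssim\sup_j|X_{2^{-j}}(x)|+U(x)+\Sigma(x).
$$
The integral of the right side over $F$ is $\lesssim s+s^2$. Letting $\eta\to0$ proves the first assertion. For the second, fix $\eta$ so that \eqref{vit} is at most $\tau/2$ and apply Chebyshev's inequality.
\end{proof}

\section{Carleson condition implies rectifiability}\label{s4}

In this section $E$ is uniformly rectifiable and \eqref{carl} holds. Put
$$
R_0=\min\big(\diam E,\ \tfrac12r_0,\ \varepsilon^2r_0\big),\qquad \Omega(z,R)=\sup_{0<r\le R}|b(z,r)-b(z,R)| .
$$
Both Theorem~\ref{th1} and Theorem~\ref{th2} come from the following inequality of John--Nirenberg type.

\begin{propo}\label{p2}
There are $c,C>0$, depending only on $n$, $K$ and the constants of $E$, such that for $z_0\in E$, $0<R\le R_0$ and $t\ge0$,
$$
\sigma\{z\in B(z_0,R):\Omega(z,R)>t\}\le C\exp\Big(-\frac{ct}{\varepsilon+\varepsilon^2}\Big)R^d .
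$$
\end{propo}

\begin{proof}
We have $\delta\le r$ on $B(z_0,r)$. So \eqref{carl} and the Cauchy--Schwarz inequality show that $\langle\mu\rangle_{B(z_0,r)}\lesssim\varepsilon$ for $r<r_0$. Summing over dyadic shells, and using $\mu\le K$ beyond the radius $r_0$, we get
\begin{equation}\label{small}
\beta(z_0,R)\lesssim\varepsilon+(R/r_0)^{1/2}\lesssim\varepsilon .
\end{equation}
Write $\mu=\mu_1+\mu_2$, where $\mu_1=\mu\chi_{B(z_0,2R)}$. For $z\in B(z_0,R)$ and $r\le R$ we have $\mathcal K_r*\mu_2(z)\lesssim(r/R)^{1/2}\beta(z_0,R)$. Lemma~\ref{l1} applies to $\mu_1$. Therefore
$$
\int_{B(z_0,R)}\int_0^R\beta(z,r)^2\,\frac{dr}r\,d\sigma(z)\lesssim\varepsilon^2R^d .
$$
We rescale to $R=1$ and apply Proposition~\ref{p1} to the map given by (DS). The result is that for each $\tau>0$ there is $C_\tau$ with
\begin{equation}\label{weak}
\sigma\{z\in B(z_0,R):\Omega(z,R)>C_\tau(\varepsilon+\varepsilon^2)\}\le\tau R^d .
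\end{equation}

Let $\vartheta(t)$ be the supremum of $R^{-d}\sigma\{z\in B(z_0,R):\Omega(z,R)>t\}$ over $z_0\in E$ and $R\le R_0$. Then $\vartheta\lesssim1$. It suffices to prove that $\vartheta(t+H)\le\frac12\vartheta(t)$, where $H=C_2(\varepsilon+\varepsilon^2)$ and $C_2$ is a large constant. We choose $C_2$ after $\tau$.

Let $\mathcal B=\{z\in E\cap B(z_0,R):\Omega(z,R)>t+H\}$. For $z\in\mathcal B$, let $r(z)$ be the largest $r\le R$ with $|b(z,r)-b(z,R)|=H/2$. The Vitali lemma gives disjoint balls $B(z_i,r_i)$, with $z_i\in\mathcal B$ and $r_i=r(z_i)$, such that each $z\in\mathcal B$ satisfies $|z-z_i|\le3r_i$ and $r(z)\le2r_i$ for some $i$.

For such $z$ and $i$, \eqref{lip} and \eqref{small} give $|b(z,r)-b(z,R)|\le H/2+C\varepsilon\le H$ when $r_i\le r\le R$. Hence $\Omega(z,r_i)>t$. Covering the points of $E$ within $3r_i$ of $z_i$ by boundedly many balls of radius $r_i$ centered on $E$, we find
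$$
\sigma(\mathcal B)\lesssim\vartheta(t)\sum_ir_i^d .
$$
Again by \eqref{lip} and \eqref{small}, every $z\in B(z_i,r_i)$ satisfies
$$
\Omega(z,R)\ge H/2-C\varepsilon>C_\tau(\varepsilon+\varepsilon^2).
$$
These balls are disjoint and lie in $B(z_0,2R)$. We cover $E\cap B(z_0,2R)$ by boundedly many balls of radius $R$ and apply \eqref{weak}, obtaining $\sum r_i^d\lesssim\tau R^d$. Thus $\vartheta(t+H)\le C\tau\vartheta(t)$ with $C$ independent of $\tau$, and we take $\tau=1/(2C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Here $R_0=\diam E$. Let $G$ be the set of $z\in E\cap B$ with $\Omega(z,R)\le\log M$. Proposition~\ref{p2} gives the bound for $\sigma(B\setminus G)$. Since $\lambda\simeq L$, we have
$$
M^{-1}L(z_0,R)\lesssim L(z,r)\lesssim ML(z_0,R),\qquad z\in G,\ 0<r\le2R .
$$
The conclusion follows from \eqref{qs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
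Choose $\varepsilon$ so that $c/(\varepsilon+\varepsilon^2)\ge2p$. Let $z_0\in E$ and $R\le R_0$, and put $g_R(z)=\sup_{r\le R}L(z,r)$. Proposition~\ref{p2}, applied to boundedly many balls of radius $R$, gives
\begin{equation}\label{rh}
\int_{B(z_0,2R)}g_R^p\,d\sigma\lesssim L(z_0,R)^pR^d .
\end{equation}
The function $L$ is continuous for $r>0$, so $g_1\in L^p_{\rm loc}(\sigma)$. By \eqref{qs}, a multiple of $g_1$ has the property required of $g$.

For $r<R$ let $\{z_i\}$ be a maximal $r$-separated subset of $E\cap B(z_0,R)$. The sets $f(B(z_i,r))$ cover $f(E\cap B(z_0,R))$. As $p\ge d$, \eqref{rh} yields
$$
\sum_i\big(\diam f(B(z_i,r))\big)^d\lesssim\int_{B(z_0,2R)}g_R^d\,d\sigma\lesssim\big(RL(z_0,R)\big)^d .
$$
Letting $r\to0$ we obtain
\begin{equation}\label{upper}
\HH^d\big(f(E\cap B(z_0,R))\big)\lesssim\big(\diam f(B(z_0,R))\big)^d .
\end{equation}

Next, by (DS) and Proposition~\ref{p2}, there are a set $F\subset\R^d$ with $|F|\gtrsim R^d$ and a map $\Phi\colon F\to E\cap B(z_0,R)$, bilipschitz with a uniform constant, such that $\Omega(\cdot,R)\lesssim1$ on $\Phi(F)$. As in the previous proof, $(f\circ\Phi)/L(z_0,R)$ is bilipschitz on $F$ with a uniform constant, and it has a Lipschitz extension to $\R^d$. This gives the inequality opposite to \eqref{upper}, and it exhibits a big piece of a Lipschitz image in $f(E\cap B(z_0,R))$.

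By quasisymmetry, $f(B(z_0,R))$ lies between two balls centered at $f(z_0)$ whose radii are comparable to its diameter. So $f(E)$ satisfies the definition of uniform rectifiability at all the scales that correspond to $R\le R_0$. If $E$ is unbounded, these are all the scales. If $E$ is compact, they include all sufficiently small scales, and the remaining ones only affect the constants.
\end{proof}

\section{Applications and an example}\label{s5}

\begin{proof}[Proof of Corollary~\ref{co1}]
Take $E=S^{n-1}$. For $z\in E$ and $r<\frac12$, polar coordinates give
$$
\nu(B(z,r))\lesssim r^{n-1}\int_0^{2r}k(t)^2\,\frac{dt}t .
$$
Thus, for every $\varepsilon>0$, condition \eqref{carl} holds with some $r_0>0$. Theorem~\ref{th2} applies for every $p$, and its pointwise inequality bounds the difference quotients of $f|_{S^{n-1}}$ in $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4}]
Suppose first that $z$ is a point at which
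\begin{equation}\label{lim}
\beta(z,r)\to0,\qquad \lambda(z,r)\to\lambda_0\in(0,\infty)\qquad(r\to0).
\end{equation}
Then $L(z,r)$ stays bounded, and by quasisymmetry the maps
$$
y\mapsto\frac{f(z+ry)-f(z)}r-A(z,r)y
$$
are equicontinuous on $Q_1$. They vanish at the origin, and by Theorem~\ref{th3} their $L^1$ distance to the constants tends to zero. Hence they tend to zero uniformly. By \eqref{conf}, all singular values of $A(z,r)$ tend to $\lambda_0$. It follows that $|f(y)-f(z)|/|y-z|\to\lambda_0$.

To verify \eqref{lim} we use the bound
\begin{equation}\label{ker}
\int_0^1\mathcal K_r(y)\,\frac{dr}r\lesssim\min\big(|y|^{-n},|y|^{-n-1/2}\big).
\end{equation}

Under the hypothesis of (a), it gives $\int_0^1\beta(z,r)\,dr/r<\infty$. So \eqref{lim} follows from \eqref{slow} and \eqref{lip}. Since $L(z,r)$ is then bounded, \eqref{der} shows that $A(z,r)$ converges to a matrix $A_0$. By the first paragraph, $f$ is differentiable at $z$ with derivative $A_0$. As $A=DT+O(L\beta)$ with $T\in\mathcal T$, the matrix $A_0$ is $\lambda_0$ times a rotation.

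At the points considered in (b), \eqref{ker} and the inequality $\beta^2\lesssim\mathcal K_r*\mu^2$ give $\int_0^1\beta(z,r)^2\,dr/r<\infty$. Up to a null set, $E$ is covered by countably many Lipschitz graphs. Let $\Phi$ be a bilipschitz parametrization of one of them, and apply Proposition~\ref{p1} to the sets
$$
F_j=\Big\{x:|x|\le j,\ \int_0^1\beta(\Phi(x),r)^2\,\frac{dr}r\le j\Big\},\qquad j=1,2,\dots
$$
We obtain \eqref{lim} at almost all the points in question.
\end{proof}

Without a Carleson condition, the identity \eqref{div} still bounds the dimension of a quasiplane. Earlier estimates in space, in terms of the maximal dilatation, are in \cite{MV,P}. The one below is quadratic, has no logarithmic factor, and involves only the averages of $\mu$.

\begin{coro}\label{co2}
Let $f$ be $K$-quasiconformal and let $E$ be a $d$-plane. If $\langle\mu\rangle_B\le m_0$ for all balls $B$ centered on $E$, then $\dim_Hf(E)\le d+C(n,K)\,m_0^2$.
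\end{coro}

\begin{proof}
Let $\Phi$ be an isometry of $\R^d$ onto $E$. In the proof of Proposition~\ref{p1} we now have $\omega=0$, and we may take $\alpha=1$. So \eqref{div} holds everywhere, with $\beta\lesssim m_0$, and also $r|\nabla\log w|\lesssim m_0$. By quasisymmetry, $w$ has polynomial growth in $x$. Let $\mathcal I(r)=\int w(x,r)^d\exp(-|x|)\,dx$. An integration by parts gives
$$
|\mathcal I'(r)|\lesssim\Big(\frac{m_0^2}r+m_0\Big)\mathcal I(r),
$$
whence $\mathcal I(r)\lesssim\mathcal I(1)\,r^{-Cm_0^2}$ for $r\le1$.

Divide a fixed cube of $E$ into cubes $P_i$ of side $r$. With constants independent of $r$, we have $\sum(\diam f(P_i))^d\lesssim r^{-Cm_0^2}$ and $\diam f(P_i)\lesssim r^\gamma$. Thus $\sum(\diam f(P_i))^{d+Cm_0^2/\gamma}$ stays bounded as $r\to0$.
\end{proof}

We finish with some comments on the hypotheses. Already in the plane, the exponent $2$ cannot be increased \cite{ABL}, and the smallness of $\varepsilon$ cannot be dropped from Theorem~\ref{th2}, since Bishop--Jones quasicircles need not have locally finite length \cite{BJ}. In the plane Theorem~\ref{thA} also has a converse, for a suitable choice of the mapping. We do not prove a converse in space.

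\begin{remark}
In Theorems~\ref{th1} and~\ref{th2} it is not enough that $E$ be $d$-regular. Choose $N$ balls of radius $\rho$, with $N\rho^d=1$, whose triples are disjoint and lie in $B(0,\frac12)$. This is possible for large $N$ because $d<n$. The homotheties of the unit ball onto these balls generate a $d$-regular Cantor set $E$.

Let $t_j=c/j$. Let $F_j$ be the identity outside the doubles $2B$ of the balls of generation $j$. On each such $B$ let it be the dilation by $\exp(-t_j)$ about the center, and on $2B\setminus B$ a radial power map. The compositions $F_1\circ\dots\circ F_j$ converge to a quasiconformal mapping $f$. We have $\mu\lesssim t_j$ and $\delta\simeq\rho^j$ on the shells $2B\setminus B$ of generation $j$, and $\mu=0$ almost everywhere else. So \eqref{carl} holds with $r_0=\infty$ and $\varepsilon^2\lesssim\sum t_j^2$, which is as small as we wish. However, $f(E)$ is covered by $N^j$ balls of radius $\rho^j\exp(-t_1-\dots-t_j)$, and therefore $\HH^d(f(E))=0$.
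\end{remark}

\end{document}
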